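\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\free}{\mathrm{free}}
\newcommand{\Pol}{\mathcal P}
\newcommand{\Cr}{\mathcal C}
\newcommand{\bA}{\mathbf A}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\less}{\lesssim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

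\title{A dimension-free bound for Gaussian matrices\\ with arbitrary covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a centered real matrix with jointly Gaussian entries. Let
$\sigma^2$ be its matrix variance, $v^2$ the norm of the covariance of its
entries, and $S^*$ its expected largest entry in the worst pair of orthonormal
bases. We prove that
$\sigma+S^*\less\E\norm X\less\sigma\sqrt{\Log(v/\sigma)}+S^*$.
Thus a two-sided bound of Lata\l a--van Handel--Youssef type holds whenever
$v\less\sigma$, with no independence assumption. In particular,
$\E\norm X\less\sigma\sqrt{\Log(v/\sigma)}+\sigma_*\sqrt{\Log n}$, where
$\sigma_*^2$ is the weak variance. The factor $\sqrt{\Log(v/\sigma)}$ is
optimal. We also prove an intrinsic freeness inequality in which no logarithm
multiplies $v$. Both results come from a degree reduction for multiplication
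by $X$ on vector-valued Gaussian polynomials.
\end{abstract}

\section{Statement and notation}
Every real $m\times n$ matrix with jointly Gaussian entries can be written as
\[
 X=X(g)=A_0+A(g),\qquad A(h)=\sum_{k=1}^Nh_kA_k,
\]
with deterministic $A_k$ and a standard Gaussian vector $g$. We write $|\cdot|$
for the Euclidean norm, $\norm\cdot$ for the spectral norm, and
$\Log x=1\vee\log x$. Put
\begin{gather*}
 \sigma^2=\Big\|\sum_{k\ge1}A_kA_k^T\Big\|\vee\Big\|\sum_{k\ge1}A_k^TA_k\Big\|,
 \qquad v=\sup_{|h|\le1}\norm{A(h)}_\HS,
 \qquad \sigma_*=\sup_{|h|\le1}\norm{A(h)},\\
 S^*=\sup_{U,V}\E\max_{i,j}|(UA(g)V)_{ij}|,
\end{gather*}
where $U,V$ range over deterministic orthogonal matrices. Then $v^2$ is the
norm of the covariance matrix of the entries, and $\sigma_*\le\sigma\wedge v$.
We exclude the trivial case $\sigma=0$. The letter $C$ and the signs
$\less,\asymp$ refer to absolute constants.

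\begin{theorem}[Two-sided bound]\label{thm:main}
If $A_0=0$, then
\begin{equation}\label{eq:main}
 \sigma+S^*\less\E\norm X\less\sigma\sqrt{\Log(v/\sigma)}+S^*.
\end{equation}
Moreover,
\begin{equation}\label{eq:weak}
 \E\norm X\less\sigma\sqrt{\Log(v/\sigma)}+\sigma_*\sqrt{\Log(m\wedge n)}.
\end{equation}
\end{theorem}

Let $X_\free=A_0\otimes1+\sum_kA_k\otimes\mathsf s_k$, where $(\mathsf s_k)$
is a free semicircular family.

\begin{theorem}[Free comparison]\label{thm:free}
For every $A_0$ and every $0<\eps\le1$,
\begin{equation}\label{eq:free}
 \E\norm X\le(1+\eps)\norm{X_\free}+C\eps^{-101}(v+S^*).
\end{equation}
The same holds with $\sigma_*\sqrt{\Log(m\wedge n)}$ in place of $S^*$.
\end{theorem}

For independent entries, $v=\sigma_*$. In that case \eqref{eq:weak} is the
bound of Bandeira and van Handel \cite{BvH}, and \eqref{eq:main} is the theorem
of Lata\l a, van Handel and Youssef \cite{LvHY}; see Remark~\ref{rem:indep}.
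That theorem was extended to $\ell_p\to\ell_q$ norms by Lata\l a and Strzelecka
\cite{LS}, and a proof with constants uniform in $p,q$ was proposed by Bednorz,
Martynek and Meller \cite{BMM}. These bounds consist of a row term, a column
term and a largest entry. Theorem~\ref{thm:main} shows that, for the spectral
norm, such a description needs only $v\less\sigma$. We do not treat other
values of $p,q$.

For a general covariance and $m=n$, the noncommutative Khintchine inequality
gives $\E\norm X\less\sigma\sqrt{\Log n}$. It is contained in \eqref{eq:weak},
because $v\le\sqrt n\,\sigma_*$. A bound by $\sigma$ plus a logarithmic multiple
of $\sigma_*$ was conjectured in \cite{Tr,vH}. Bandeira, Boedihardjo and van
Handel disproved it \cite[Section~8.1]{BBvH}, and proved instead that
\begin{equation}\label{eq:BBvH}
 \E\norm X\le\norm{X_\free}+C\sqrt{\sigma v}\,(\Log n)^{3/4}.
\end{equation}
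An approach to such inequalities through Fock spaces is developed in
\cite{BKNPW}. By \eqref{eq:weak}, the conjectured bound is true when
$v\less\sigma$, and it never fails by more than $\sqrt{\Log(v/\sigma)}$.
Section~\ref{sec:sharp} shows that this loss occurs. By \eqref{eq:free}, the
conditions $v=o(\sigma)$ and $\sigma_*\sqrt{\Log n}=o(\sigma)$ already imply
$\E\norm X\le(1+o(1))\norm{X_\free}$.

The condition $v\le\sigma$ holds for all matrices with independent rows. It
also holds for the matrix $(\pm g_{c(i,j)})$ of any signed Latin square $c$, and
for Toeplitz, Hankel and group matrices. In these patterned examples
$v=\sigma$, so \eqref{eq:BBvH} does not improve on the Khintchine inequality.

For symmetric $X$, let $\Lambda(j)$ be the norm of multiplication by $X$ on
vector-valued polynomials of degree at most $j$. The proofs rest on the
estimates
\begin{equation}\label{eq:roadmap}
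 \norm{\E X^{2j}}\le\Lambda(j)^{2j},\qquad
 \Lambda(j)\le(1+J^{-1/100})\Lambda(4J)+50\sigma_*\sqrt j.
\end{equation}
The first is immediate. The second holds for all $j$ and all integers
$J\ge C\Log^{100}(v/\sigma)$, and is proved in
Sections~\ref{sec:cross}--\ref{sec:reduce}. Section~\ref{sec:small} bounds
$\Lambda(4J)$, and Section~\ref{sec:completion} passes from moments to norms.

\section{Polynomial conventions and standard inputs}\label{sec:tools}
In Sections~\ref{sec:tools}--\ref{sec:small}, all $A_k$ are real symmetric
$d\times d$ matrices. For a family $\xi=(\xi_k)$ of random vectors, put
$|\xi|^2=\sum_k|\xi_k|^2$ and $\norm\xi_p=(\E|\xi|^p)^{1/p}$. We write
$\bA\psi=(A_k\psi)_{k\ge1}$ and $\nabla\psi=(\partial_k\psi)_k$. Note that
$|\bA\psi|\le\sigma|\psi|$.

For real $j\ge0$, let $\Pol_j$ be the space of $\R^d$-valued polynomials in $g$
of degree at most $j$, and set
\[
 \Lambda(j)=\sup\{\norm{X\psi}_2:\psi\in\Pol_j,\ \norm\psi_2\le1\}.
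\]
An $L_2$ bound for a linear map on $\Pol_j$ extends to families and to
complex-valued polynomials by summing squares. By conditioning, it also extends
to polynomials with random coefficients independent of $g$. We use these
extensions without comment.

The following facts are standard; see \cite{Ja,LT} for the Gaussian ones.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item\label{tool:chaos} For $\psi\in\Pol_j$ and $p\ge2$, one has
$\norm{\nabla\psi}_2\le\sqrt j\norm\psi_2$ and
$\norm\psi_p\le(p-1)^{j/2}\norm\psi_2$. The adjoint of $\partial_k$ is
$\partial_k^*=g_k-\partial_k$, and for polynomials $\chi_k$,
\begin{equation}\label{eq:skorokhod}
 \Big\|\sum_k\partial_k^*\chi_k\Big\|_2^2
 =\norm\chi_2^2+\sum_{k,l}\E\langle\partial_l\chi_k,\partial_k\chi_l\rangle.
\end{equation}
\item\label{tool:iso} The $t$-neighborhood of a set of Gaussian measure at
least $1/2$ has measure at least $1-e^{-t^2/2}$. We also use Sudakov minoration
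and the equivalence of moments of Gaussian norms.
\item\label{tool:price} Say that jointly Gaussian standard vectors $g,g'$ have
correlation $t$ if $\E g'g^T=tI$. Let $F$ be a smooth function of several such
vectors, with derivatives of polynomial growth. If only the correlation $t$ of
$g,g'$ varies, then $\partial_t\E F=\sum_l\E\,\partial_{g_l}\partial_{g'_l}F$.
If $P$ is a polynomial of degree $b$, then $\E F(g)P(g')$ is a polynomial in
$t$ of degree at most $b$, by Mehler's formula.
\item\label{tool:cheb} The Chebyshev polynomial $\mathsf T_M$ is bounded by one
on $[-1,1]$ and satisfies $\mathsf T_M(\cosh x)=\cosh Mx$. Hence
$|\mathsf T_M(x)|\ge\frac12e^{M\sqrt w}$ if $|x|\ge1+w$ and $0<w\le1$. By its
extremal property, every polynomial $P$ of degree at most $M$ satisfies
\begin{equation}\label{eq:extrapolate}
 |P(1)|\le e^{2M\sqrt\eps}\max_{|x|\le1-\eps}|P(x)|\qquad(0<\eps\le1/2).
\end{equation}
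\item\label{tool:lehner} One has $\sigma\le\norm{X_\free}$, and Lehner's
formula \cite{Le}, in the form given in \cite[Section~2.1]{BBvH}, reads
\[
 \norm{X_\free}=\max_\pm\inf_{Z>0}
 \lambda_{\max}\Big(Z^{-1}\pm A_0+\sum_{k\ge1}A_kZA_k\Big).
\]
By operator convexity of the inverse, $Z$ may be taken real.
\end{enumerate}

Write $A(g)=\mathsf a+\mathsf a^*$, where $\mathsf a=\sum_kA_k\partial_k$.
Applying \ref{tool:chaos} to this decomposition, and to the bound
$\norm{A(g)}\le\sigma_*|g|$, gives
\begin{equation}\label{eq:apriori}
 \sigma\le\Lambda(j)\le\norm{A_0}
 +2\min\big(\sigma\sqrt{j+1},\ \sigma_*\sqrt{j+N}\big).
\end{equation}

\begin{lemma}[Spectral cutoff]\label{lem:cutoff}
Let $\psi\in\Pol_i$, let $M\ge1$ be an integer, and let $0<w\le1$. If
$z\ge(1+w)\Lambda(i+M)$, then
$\norm{\one_{[z,\infty)}(X)\psi}_2\le2e^{-M\sqrt w}\norm\psi_2$.
\end{lemma}
\begin{proof}
The compression of $X$ to $\Pol_{i+M}$ is self-adjoint and has norm at most
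$L=\Lambda(i+M)$. Its first $M$ powers act on $\psi$ as those of $X$ do. Thus
$\norm{\mathsf T_M(X/L)\psi}_2\le\norm\psi_2$, and \ref{tool:cheb} applies.
\end{proof}

\begin{lemma}[Thinning]\label{lem:thin}
Let $g=tg'+\sqrt{1-t^2}\,g''$, where $g',g''$ are independent and
$t=1-\eps\in(0,1)$. Let $i$ be an integer and $\psi\in\Pol_i$ a unit vector.
Then $\psi(g)=\psi'+\psi''$, where both terms have total degree at most $i$,
the degree of $\psi'$ in $g'$ is at most $(1-\eps/2)i$, and
\[
 \norm{\psi'}_2\le1,\qquad\norm{\psi''}_2\le e^{-\eps i/16}.
\]
\end{lemma}
\begin{proof}
By the addition formula for Hermite polynomials, an element of the $b$th Wiener
chaos splits into orthogonal components of orders $(e,b-e)$ in $(g',g'')$.
These carry the fractions $\binom bet^{2e}(1-t^2)^{b-e}$ of its squared norm.
Let $\psi''$ collect the components with $e>(1-\eps/2)i$. Chernoff's bound gives
$\norm{\psi''}_2^2\le\Prob\{\mathrm{Bin}(i,\eps)<\eps i/2\}\le e^{-\eps i/8}$.
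\end{proof}

Fix a smooth nondecreasing function $f_0$ equal to zero on $(-\infty,0]$ and to
one on $[1,\infty)$. The \emph{step on} $[z,z+w]$ is $f(x)=f_0((x-z)/w)$.

\begin{lemma}[Derivative of a step]\label{lem:step}
For this $f$ there is a deterministic signed measure $\nu$, independent of $l$,
such that
\[
 \partial_lf(X)=\int UA_lU'\,d\nu,
\]
where each of $U,U'$ has the form $\cos(sX)$ or $\sin(sX)$. The total variation
of $\nu$ is at most $C/w$. The part on which the frequency $|s|$ of $U'$
exceeds $L$ has total variation at most $Cw^{-1}(wL)^{-21}$.
\end{lemma}
\begin{proof}
Write $f'(x)=\int b(s)e^{\mathrm isx}\,ds$. Then $|b(s)|=|b_0(ws)|$ for a fixed
Schwartz function $b_0$. Take the real part of Duhamel's formula
\[
 \partial_lf(X)=\int b(s)\int_0^1
 e^{\mathrm i(1-\alpha)sX}A_le^{\mathrm i\alpha sX}\,d\alpha\,ds.\qedhere
\]
\end{proof}

\section{A crossing estimate tested on product vectors}\label{sec:cross}
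For families $\zeta,\xi$ of vectors in $\R^d$ and a real matrix $T$, define the
crossing
\[
 \Cr(\zeta,T,\xi)=\sum_{k,l}\langle\zeta_k,A_lTA_k\xi_l\rangle.
\]
If $T$ does not depend on $g$, then \eqref{eq:skorokhod} gives
\begin{equation}\label{eq:creation}
 \norm{T\mathsf a^*\psi}_2^2
 =\norm{T\bA\psi}_2^2+\E\,\Cr(\nabla\psi,T^TT,\nabla\psi).
\end{equation}
The first bound of the next lemma is of the kind used in \cite{BBvH} to control
Tropp's alignment parameter \cite{Tr}.

\begin{lemma}[Deterministic crossings]\label{lem:det}
One has
\begin{equation}\label{eq:det1}
 |\Cr(\zeta,T,\xi)|\le\sigma v\norm T\,|\xi|\,|\zeta|.
\end{equation}
If $T^TT\le P$, $\rho=\sum_l\xi_l\xi_l^T$ and
$\Theta_{kl}=\tr(A_kPA_l\rho^{1/2})$, then also
\begin{equation}\label{eq:det2}
 |\Cr(\zeta,T,\xi)|^2\le\sigma v\,|\xi|\,|\zeta|^2\norm\Theta_\HS.
\end{equation}
\end{lemma}
\begin{proof}
Take singular value decompositions $\xi_l=\sum_a\alpha_ah_{a,l}e_a$ and
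$\zeta_k=\sum_b\beta_bh'_{b,k}e'_b$. Then
$\Cr=\sum_{a,b}\alpha_a\beta_b\langle A(h_a)e'_b,TA(h'_b)e_a\rangle$. Hence
$\Cr^2\le I_1I_2$, where
\[
 I_1=\sum_{a,b}\alpha_a\beta_b|A(h_a)e'_b|^2,\qquad
 I_2=\sum_{a,b}\alpha_a\beta_b|TA(h'_b)e_a|^2.
\]
By orthonormality, the sum of $|A(h_a)e'_b|^2$ over $a$ is at most $\sigma^2$,
and its sum over $b$ is at most $v^2$. Schur's test gives
$I_1\le\sigma v|\xi||\zeta|$. In the same way,
$I_2\le\norm T^2\sigma v|\xi||\zeta|$. Since
$\rho^{1/2}=\sum_a\alpha_ae_ae_a^T$, we also have
$I_2\le\sum_b\beta_b\langle h'_b,\Theta h'_b\rangle\le|\zeta|\norm\Theta_\HS$.
\end{proof}

For random $T$, the norm in \eqref{eq:det1} can be replaced by a quantity that
involves only deterministic vectors. No independence between $T$, $\xi$ and
$\zeta$ is assumed.

\begin{proposition}[Random crossings]\label{prop:cross}
Let $\zeta,T,\xi,P$ be random, with all moments finite and $T^TT\le P$. Put
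$\rho=\sum_l\xi_l\xi_l^T$. Suppose that, for all $u,y\in\R^d$,
\begin{equation}\label{eq:product}
 \E\big[|Pu|^2\langle y,\rho y\rangle\big]\le\delta\,|u|^2\,\E\langle y,\rho y\rangle.
\end{equation}
Then $\E|\Cr(\zeta,T,\xi)|\le\sigma v\,\delta^{1/4}\norm\xi_2\norm\zeta_2$.
\end{proposition}
\begin{proof}
Let $\bar\rho=\E\rho$, so that $\tr\bar\rho=\norm\xi_2^2$. By \eqref{eq:det2}
and H\"older's inequality with exponents $4,2,4$, it suffices to prove
\begin{equation}\label{eq:Theta}
 \E\norm\Theta_\HS^2\le\delta\,\sigma^2v^2\tr\bar\rho.
\end{equation}
Almost surely the range of $\rho$ lies in that of $\bar\rho$. Negative powers
of $\bar\rho$ are taken on this range and set to zero on its complement.

Identify matrices with vectors in $\R^d\otimes\R^d$. Let
$\Gamma=\sum_k\langle A_k,\cdot\rangle A_k$ be the covariance operator, so that
$\norm\Gamma=v^2$. Put
\[
 D=I\otimes\bar\rho^{1/4},\qquad
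 K=P\otimes\big(\bar\rho^{-1/4}\rho^{1/2}\bar\rho^{-1/4}\big),\qquad
 \mathcal E(Z)=\E\,KZK.
\]
Since $\Theta_{kl}=\langle A_k,DKDA_l\rangle$, we have
\[
 \E\norm\Theta_\HS^2=\langle D\Gamma D,\mathcal E(D\Gamma D)\rangle_\HS.
\]
Moreover,
\[
 \norm{D\Gamma D}_\HS^2\le\tr(D^4\Gamma^2)\le v^2\tr(D^4\Gamma)
 =v^2\sum_k\tr(A_k^2\bar\rho)\le\sigma^2v^2\tr\bar\rho.
\]
It remains to show that $\mathcal E$ has norm at most $\delta$ for the
Hilbert--Schmidt inner product.

Put $\widetilde K=P\otimes(\rho^{1/2}\bar\rho^{-1/2})$. This operator sends
product vectors to product vectors, and \eqref{eq:product} gives
$\E|\widetilde K(u\otimes y)|^2\le\delta|u\otimes y|^2$. Take $q$ independent
copies, condition successively, and sum over a product basis. This yields
$\E\norm{\widetilde K_q\cdots\widetilde K_1}_\HS^2\le d^2\delta^q$. Also
$K_q\cdots K_1=D^{-1}\widetilde K_q\cdots\widetilde K_1D$. As $K$ is symmetric,
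$\mathcal E$ is self-adjoint, and therefore
\[
 \norm{\mathcal E}^q=\norm{\mathcal E^q}\le\E\norm{K_q\cdots K_1}_\HS^2
 \le\norm D^2\norm{D^{-1}}^2d^2\delta^q.
\]
Taking $q$th roots and letting $q\to\infty$ proves \eqref{eq:Theta}.
\end{proof}

\begin{remark}
The last limit is where the dimension disappears. The argument was suggested by
the monogamy inequalities behind the faithfulness of squashed entanglement
\cite{BCY,LW}, which also use the stability of separable states under local
operations. No result of those papers is needed.
\end{remark}

\section{Powers applied to a fixed vector}\label{sec:local}
This section provides the hypothesis \eqref{eq:product}. A \emph{weight of
order} $i$ is a sum $\phi$ of squares of polynomials of degree at most $i$, in
variables jointly Gaussian with $g$, such that $\E\phi=1$. By \ref{tool:chaos},
$\norm\phi_q\le(2q-1)^i$ for $q\ge1$. In both lemmas, $i,R\ge1$ are integers,
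$\phi$ is a weight of order $i$, and $u\in\R^d$ is a unit vector.

\begin{lemma}[Local bound with a sharp leading term]\label{lem:local}
Let $R\le i$. Suppose that $\eta>0$ and the integer $s$ satisfy
$(1+\eta)^s\ge2R(7\sqrt i)^R$. Then
\[
 \E\,\phi|X^Ru|^2\le5\lambda^{2R},\qquad
 \lambda=(1+\eta)\Lambda(s+R)+6\sigma_*\sqrt i.
\]
\end{lemma}
\begin{proof}
Put $L=\Lambda(s+R)$ and $t=6\sqrt i$. Let $\Pi$ be the spectral projection of
$X$ on $\{|x|>(1+\eta)L\}$. For $|h|\le t$, write $H=A(h)$ and $Z=X(I-\Pi)+H$.
Then $\norm Z\le\lambda$ and
\begin{equation}\label{eq:telescope}
 (X+H)^Ru=Z^Ru+\sum_{b=0}^{R-1}Z^{R-1-b}X\Pi(X+H)^bu.
\end{equation}
For every $y$, we have $|X\Pi y|\le((1+\eta)L)^{-s}|X^{s+1}y|$.

Expand $X^{s+1}(X+H)^bu$ into words. A word with $e$ letters $H$ has the form
$\sum h_{k_1}\cdots h_{k_e}y_{k_1\dots k_e}$, where the family $y$ does not
depend on $h$. Its length is at most $t^e|y|$. The family $y$ is obtained from
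$u$ by $e$ applications of $\bA$ and $s+1+b-e$ multiplications by $X$. Since
$\sigma\le L$, it follows that $\norm y_2\le L^{s+1+b}$. Consequently,
\[
 \Big\|\sup_{|h|\le t}|X\Pi(X+H)^bu|\Big\|_2\le(1+\eta)^{-s}(1+t)^bL^{b+1}.
\]
The supremum over $h$ of the length of the sum in \eqref{eq:telescope} thus has
$L_2$ norm at most $\lambda^R/2$. With probability at least $1/2$, we therefore
have $|X(g+h)^Ru|\le2\lambda^R$ for all $|h|\le t$.

By \ref{tool:iso}, $\Prob\{|X^Ru|>2\lambda^R\}\le e^{-18i}$. H\"older's
inequality and \ref{tool:chaos} now give
\[
 \E\,\phi|X^Ru|^2\le4\lambda^{2R}+\norm\phi_2\norm{X^Ru}_8^2\,e^{-9i/2}
 \le\big(4+3^i7^Re^{-9i/2}\big)\lambda^{2R}\le5\lambda^{2R}.\qedhere
\]
\end{proof}

\begin{lemma}[Explicit local bound]\label{lem:explicit}
If $A_0=0$, then
$\E\,\phi|X^Ru|^2\le\big(C\sigma\sqrt R+C\sigma_*\sqrt i\big)^{2R}$.
\end{lemma}
\begin{proof}
Let $p=2+2i/R$. The exponent conjugate to $p/2$ is $1+R/i$, so
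$\E\,\phi|X^Ru|^2\le e^{2R}\norm{X^Ru}_p^2$. For a deterministic family $y$,
Gaussian concentration gives $\norm{A(g)y}_p\le\kappa|y|$, where
$\kappa=\sigma+C\sigma_*\sqrt p$.

Wick's formula writes $X^Ru$ as a sum over partial pairings of the $R$ factors.
Paired factors have equal indices, and the $b$ unpaired Gaussian variables form
a Wick product. If $g=b^{-1/2}(g^1+\dots+g^b)$ with independent standard $g^a$,
then
\[
 {:}g_{k_1}\cdots g_{k_b}{:}=b^{b/2}\,\E\big[g^1_{k_1}\cdots g^b_{k_b}\mid g\big].
\]
Each term is therefore $b^{b/2}$ times the conditional expectation of a vector
obtained from $u$ in $R$ steps. An unpaired factor multiplies by a new
independent matrix $A(g^a)$. The first factor of a pair applies $\bA$ and
creates an index. The second applies the adjoint of $\bA$ to that index. By
successive conditioning, the resulting vector has $L_p$ norm at most
$\kappa^R$.

There are at most $\binom RbR^{(R-b)/2}$ pairings with $b$ unpaired factors.
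Hence $\norm{X^Ru}_p\le(2\sqrt R\,\kappa)^R$. Since $\sigma_*\le\sigma$, this
proves the lemma.
\end{proof}

\section{Reducing the degree}\label{sec:reduce}
\begin{proposition}[Degree reduction]\label{prop:reduce}
There is an absolute constant $J_0$ with the following property. Let $J\ge J_0$
be an integer, and suppose that $\Lambda(4J)\le B$ and $v\le B\exp(J^{0.01})$.
Then
\[
 \Lambda(j)\le(1+J^{-0.01})B+50\sigma_*\sqrt j\qquad(j\ge0).
\]
\end{proposition}
The proof is by contradiction and occupies this section. At a degree $j$ where
the bound fails, fixed vectors hardly see the spectrum near $\Lambda(j)$. The
crossing estimate then shows that this part of the spectrum is stable under a
small resampling of $g$. But resampling lowers the degree, and a polynomial of
lower degree cannot reach that part of the spectrum. All comparisons between
powers of $j$ below hold once $J_0$ is large.

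\subsection{An extremal degree}
For $x\ge J$, put
\[
 D(x)=(1+J^{-0.01}-x^{-0.01})B+50\sigma_*\sqrt x.
\]
It suffices to prove $\Lambda\le D$ on $[J,\infty)$. Suppose that this fails.
By \eqref{eq:apriori}, the upper limit of $\Lambda/D$ at infinity is at most
$1/25$. The ratio therefore attains its maximum at an integer $j$, and $j>4J$.

Rescale so that $\Lambda(j)=1$. Then
\[
 B\le D(j)<1,\qquad\sigma\le1,\qquad v\le\exp(j^{0.01}),\qquad
 \Lambda(x)\le D(x)/D(j)\quad(x\ge J).
\]
Differentiation shows that $x^{-0.01}/200\le xD'(x)/D(x)\le1/2$. For
$0\le\eps\le1/2$, we get
\begin{equation}\label{eq:slopes}
 \Lambda((1-\eps)j)\le\frac{D((1-\eps)j)}{D(j)}\le1-\frac{\eps j^{-0.01}}{400},
 \qquad\Lambda((1+\eps)j)\le1+\eps.
\end{equation}
Since $50(2^{-1/2}-2^{-1})>9$ and $D(j)<1$, we also have
\begin{equation}\label{eq:gap}
 \Lambda(j/4)+9\sigma_*\sqrt j\le\frac{D(j/2)}{D(j)}\le1-\frac{j^{-0.01}}{800}.
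\end{equation}

Fix the parameters
\[
 r=\lceil j^{0.04}\rceil,\qquad M=\lceil j^{1/3}\rceil,\qquad
 i=j+\lceil j^{0.7}\rceil,\qquad\theta=j^{-0.07}.
\]
Apply Lemma~\ref{lem:local} to weights of order $2j$, with $R=2r$,
$s=\lfloor j/8\rfloor$ and $\eta=j^{-0.02}$. By \eqref{eq:gap},
$\lambda\le e^{-\eta}$. Thus, for every such weight and every unit vector $u$,
\begin{equation}\label{eq:invisible}
 \E\,\phi|X^{2r}u|^2\le5\exp(-4j^{0.02}).
\end{equation}

\subsection{One more coefficient removes the top of the spectrum}
Let $\Pi=\one_{[1-\theta,\infty)}(X)$.

\begin{lemma}\label{lem:fresh}
In the situation above, $\norm{\Pi\bA\psi}_2\le j^{-1}\norm\psi_2$ for every
$\psi\in\Pol_i$.
\end{lemma}
\begin{proof}
Let $\norm\psi_2=1$ and $\eps=j^{-0.05}$, and let $f$ be the step on
$[1-2\theta,1-\theta]$. Take standard Gaussian vectors $g^1,g^2,g^3$ such that
$g^2$ has correlation $a$ with each of $g^1,g^3$, while $g^1,g^3$ have
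correlation $t$. They exist whenever $2a^2\le1+t\le2$. Define
\[
 \psi=\psi(g^1),\qquad W=X(g^2)^r,\qquad Y=X(g^3),\qquad
 \Phi(a,t)=\norm{f(Y)^{1/2}W\bA\psi}_2^2.
\]
By \eqref{eq:slopes}, $\Lambda(i+r)^r\le(1+2j^{-0.3})^r\le2$. Hence every
polynomial $\chi$ of total degree at most $i$ in these vectors satisfies
\begin{equation}\label{eq:W}
 \norm{W\bA\chi}_2\le2\norm\chi_2.
\end{equation}
We first bound $\Phi(a,1)$ for $|a|\le1-\eps$. For such $a$, all
$t\in[1-\eps,1]$ are allowed.

At $t=1-\eps$, split $\psi=\psi'+\psi''$ by Lemma~\ref{lem:thin}, with
$g'=g^3$. Condition on the components of $g^1,g^2$ that are independent of
$g^3$. Then $W\bA\psi'$ has degree at most $i'=(1-\eps/2)i+r$ in $g^3$. We have
$i'+M\le(1-\eps/3)j$, so \eqref{eq:slopes} gives
$(1+\theta)\Lambda(i'+M)\le1-2\theta$. By Lemma~\ref{lem:cutoff} and
\eqref{eq:W},
\begin{equation}\label{eq:start}
 \Phi(a,1-\eps)^{1/2}\le4e^{-M\sqrt\theta}+2e^{-\eps i/16}\le\exp(-j^{0.02}).
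\end{equation}

Next, \ref{tool:price} and Lemma~\ref{lem:step} give
\begin{align*}
 \partial_t\Phi(a,t)
 &=2\sum_{k,l}\E\big\langle WA_k\psi,(\partial_lf(Y))WA_k\partial_l\psi\big\rangle\\
 &=2\int\E\,\Cr(UW\bA\psi,\,U'W,\,\nabla\psi)\,d\nu.
\end{align*}
No derivative falls on $W$, because the correlations of $g^2$ are fixed. Apply
Proposition~\ref{prop:cross} with $P=W^2$. The function
$\sum_l\langle y,\partial_l\psi\rangle^2$ is a multiple of a weight of order
$2j$. So \eqref{eq:invisible} gives \eqref{eq:product} with
$\delta=5\exp(-4j^{0.02})$, and
\[
 |\partial_t\Phi(a,t)|\le C\theta^{-1}\sqrt j\,\exp(j^{0.01}-j^{0.02}).
\]
Together with \eqref{eq:start}, this yields
$0\le\Phi(a,1)\le\exp(-j^{0.02}/2)$ for $|a|\le1-\eps$.

The integrand defining $\Phi$ has degree at most $2r$ in $g^2$. By
\ref{tool:price}, $a\mapsto\Phi(a,1)$ is a polynomial of degree at most $2r$ on
$[-1,1]$. Since $r\sqrt\eps\le2j^{0.015}$, inequality \eqref{eq:extrapolate}
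gives $\Phi(1,1)\le\exp(-j^{0.02}/4)$. At $a=t=1$ the three vectors coincide,
and hence
\[
 \Phi(1,1)\ge(1-\theta)^{2r}\norm{\Pi\bA\psi}_2^2
 \ge\tfrac12\norm{\Pi\bA\psi}_2^2.\qedhere
\]
\end{proof}

\subsection{Stability under resampling}
From now on, $w=j^{-0.62}$ and $\eps=j^{-0.6}$, and $f$ is the step on
$[1-3w,1-2w]$.

Choose a unit vector $\psi_0\in\Pol_j$ with $\norm{X\psi_0}_2=1$. Let $\chi$ be
its spectral component on $\{|x|\ge1-w\}$. Then
\[
 1\le(1-w)^2+\E\langle X^2\psi_0,\chi\rangle\le1-w+2\norm\chi_2,
\]
so $\norm\chi_2\ge w/2$. By \ref{tool:cheb}, the polynomial
$\mathsf T_M(X/(1-2w))\psi_0$ has norm at least $\frac w4e^{M\sqrt w}\ge2$. Its
component on $\{|x|\le1-2w\}$ has norm at most one. Normalize it to a unit
vector $\psi\in\Pol_{j+M}$. Everything proved so far applies equally to $-X$,
so we may assume that $\E\langle\psi,f(X)\psi\rangle\ge3/8$.

For $g'$ of correlation $t$ with $g$, put
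\[
 \Psi(t)=\E\langle\psi(g'),f(X(g))\psi(g')\rangle.
\]
We have $(1-\eps/2)(j+M)+M\le(1-\eps/3)j$, and \eqref{eq:slopes} gives
$(1+w)\Lambda((1-\eps/3)j)\le1-3w$. By Lemmas~\ref{lem:cutoff} and
\ref{lem:thin},
\begin{equation}\label{eq:ends}
 \Psi(1)\ge\tfrac38,\qquad
 \Psi(1-\eps)\le\big(2e^{-M\sqrt w}+e^{-\eps j/16}\big)^2\le\tfrac18.
\end{equation}
Write $\psi=\psi(g')$ and $F=((\partial_lf(X))\psi)_l$. By \ref{tool:price} and
\ref{tool:chaos},
\begin{equation}\label{eq:Psi}
 |\Psi'(t)|\le2\sqrt{2j}\,\norm F_2.
\end{equation}
We estimate $(I-\Pi)F$ and $\Pi F$ separately.

For $x<1-\theta$, the divided difference of $f$ at $(x,y)$ is $f(y)/(y-x)$ if
$y\ge1-3w$, and is zero otherwise. Therefore
\[
 (I-\Pi)\,\partial_lf(X)
 =\int_0^\infty(I-\Pi)e^{s(X-I)}A_l\,e^{-s(X-I)}f(X)\,ds.
\]
The factors to the left and right of $A_l$ have norms at most $e^{-s\theta}$
and $e^{3sw}$. Thus $\norm{(I-\Pi)F}_2\le\sigma/(\theta-3w)\le2/\theta$.

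For the other part, $\Pi$ commutes with the matrices $U$ of
Lemma~\ref{lem:step}, so
\[
 \norm{\Pi F}_2\le\int\norm{\Pi\bA U'\psi}_2\,d|\nu|.
\]
The integrand is at most one. Hence frequencies larger than $j^{0.65}$
contribute at most $Cj^{0.62-0.63}$. For the other frequencies, replace $U'$ by
its Taylor polynomial of degree $q-1$, where $q=\lceil j^{0.68}\rceil$. This
changes $U'\psi$ in $L_2$ by at most
\[
 \frac{j^{0.65q}\norm{X^q\psi}_2}{q!}\le\Big(\frac{2ej^{0.65}}q\Big)^q\le\frac1j.
\]
The approximant has norm at most two and degree at most $j+M+q\le i$ in $g$. By
Lemma~\ref{lem:fresh}, the integrand is then at most $3/j$. The total variation
of $\nu$ is at most $Cj^{0.62}$, so $\norm{\Pi F}_2\le C$.

Now \eqref{eq:Psi} gives $|\Psi'(t)|\le Cj^{0.57}$. Hence
$\Psi(1)-\Psi(1-\eps)\le Cj^{-0.03}$, which contradicts \eqref{eq:ends}. This
proves Proposition~\ref{prop:reduce}.\qed

\section{Bounds at small degree}\label{sec:small}
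Put $V=e\vee(v/\sigma)$, so that $\log V=\Log(v/\sigma)$.

\begin{lemma}[Logarithmic growth]\label{lem:log}
If $A_0=0$, then $\Lambda(j)\less\sigma\sqrt{\log(jV)}+\sigma_*\sqrt j$ for
$j\ge1$.
\end{lemma}
\begin{proof}
Call the right side $D(j)$, and let $\kappa=\sup_{j\ge1}\Lambda(j)/D(j)$. We may
assume that $\kappa>2$. By \eqref{eq:apriori}, the supremum is attained at an
integer $j\ge\kappa^2/8$. Rescale so that $\Lambda(j)=1$. Then
$\sigma\le D(j)=1/\kappa$ and $\Lambda(j+1)\le D(j+1)/D(j)\le1+1/j$.

The compression of $X$ to $\Pol_{j+1}$ has norm at least one. After a change of
sign, it has a unit eigenvector $\psi$ with eigenvalue $L\ge1$. Then
\[
 \norm{(X-L)\psi}_2^2=\norm{X\psi}_2^2-L^2\le3/j.
\]
Write $g=(g^1+g^2)/\sqrt2$ with independent standard vectors, and put
$X_b=A(g^b)$. The matrix $\sqrt2X_1-X$ is a copy of $X$ independent of $g$.
Hence $\norm{(\sqrt2X_1-L)\psi}_2\le\sigma+\sqrt{3/j}$. For
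$\Pi=\one_{[1/2,\infty)}(X_1)$, it follows that
$\norm{(I-\Pi)\psi}_2\less1/\kappa$.

Let $\chi=\mathsf a_2^*\psi$, where $\mathsf a_2^*$ is the operator
$\mathsf a^*$ in the variable $g^2$. Then
\[
 \E\langle\psi,\chi\rangle=\tfrac12\E\langle\psi,X_2\psi\rangle
 =\frac L{2\sqrt2}\ge\frac13.
\]
Let the unitary $\mathsf U_\alpha$ multiply the $b$th chaos in $g^2$ by
$e^{\mathrm ib\alpha}$. Then $\mathsf a_2^*$ is the average of
$e^{-\mathrm i\alpha}\mathsf U_\alpha X_2\mathsf U_{-\alpha}$ over
$\alpha\in[0,2\pi]$. Thus $\norm\chi_2\le\Lambda(j+1)\le2$.

Take $R=\lceil\log(jV)\rceil$. Since $|\Pi u|\le2^R|X_1^Ru|$,
Lemma~\ref{lem:explicit} gives \eqref{eq:product} for $P=\Pi$ and
$\xi=\nabla_{g^2}\psi$, with $\delta=(C/\kappa)^{2R}$. If $\kappa$ exceeds an
absolute constant, then $\delta^{1/4}\le1/(jV)$. As $\Pi$ does not depend on
$g^2$, identity \eqref{eq:creation} and Proposition~\ref{prop:cross} give
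\[
 \norm{\Pi\chi}_2^2\le\sigma^2+\sigma v\,\frac{j+1}{jV}\le3\sigma^2.
\]
Therefore
$1/3\le\norm{\Pi\chi}_2+\norm{(I-\Pi)\psi}_2\norm\chi_2\less1/\kappa$, and so
$\kappa\less1$.
\end{proof}

\begin{proposition}[Dimension-free moments]\label{prop:moments}
If $A_0=0$, then for every integer $j\ge1$,
\[
 \norm{\E X^{2j}}^{1/2j}\le\Lambda(j)
 \less\sigma\sqrt{\Log(v/\sigma)}+\sigma_*\sqrt j.
\]
\end{proposition}
\begin{proof}
The first inequality follows from $\norm{X^ju}_2\le\Lambda(j)^j|u|$. Let
$J=\lceil J_0\vee(\log V)^{100}\rceil$. For $j\le4J$, we have
$\log(jV)\less\log V$, and Lemma~\ref{lem:log} gives the second inequality. For
$j>4J$, apply Proposition~\ref{prop:reduce} with $B=\Lambda(4J)$. This is allowed
because $v\le\sigma V\le B\exp(J^{0.01})$.
\end{proof}

The last lemma of this section is a form of intrinsic freeness at bounded
degree; compare \cite{BBvH,BKNPW}.

\begin{lemma}[Free bound]\label{lem:lowfree}
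For every $A_0$, one has $\Lambda(j)\le\norm{X_\free}+2\sqrt{\sigma v(j+1)}$.
\end{lemma}
\begin{proof}
Let $z>\norm{X_\free}$. By \ref{tool:lehner}, there is $Z>0$ with
$Z^{-1}+A_0+\sum_kA_kZA_k\le zI$. For $b>0$, put $Z_1=(Z^{-1}+bI)^{-1}$. Then
$Z_1\le Z$ and $\norm{Z_1}\le1/b$. For a unit vector $\psi\in\Pol_{j+1}$,
\eqref{eq:creation} and \eqref{eq:det1} give
\begin{align*}
 \E\langle\psi,X\psi\rangle
 &=\E\langle\psi,A_0\psi\rangle+2\E\langle\psi,\mathsf a^*\psi\rangle\\
 &\le\E\langle\psi,(A_0+Z_1^{-1})\psi\rangle+\norm{Z_1^{1/2}\mathsf a^*\psi}_2^2
 \le z+b+\sigma v(j+1)/b.
\end{align*}
The same holds for $-X$. This bounds the norm of the compression of $X$ to
$\Pol_{j+1}$, which is at least $\Lambda(j)$. Optimize over $b$ and $z$.
\end{proof}

\section{Completion of the norm bounds}\label{sec:completion}
We return to an $m\times n$ matrix $X$. Its symmetric dilation
$\left(\begin{smallmatrix}0&X\\X^T&0\end{smallmatrix}\right)$ has the same norm,
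free norm, $\sigma$ and $\sigma_*$, while $v$ is multiplied by $\sqrt2$.
Compressing a symmetric matrix to a deterministic subspace does not increase
$\sigma$, $v$ or $\Lambda$. We also use that $x\mapsto x\sqrt{\Log(v/x)}$ is
increasing.

For $k\le m\wedge n$, choose successively unit vectors $u_k\in\R^m$ and
$y_k\in\R^n$, orthogonal to their predecessors, that maximize the variance
$s_k^2$ of $\gamma_k=\langle u_k,A(g)y_k\rangle$. Set $s_k=0$ for larger $k$.
Then $\sigma_*=s_1\ge s_2\ge\cdots$, and
\begin{equation}\label{eq:tau}
 \tau:=\max_ks_k\sqrt{\Log k}\le\sigma_*\sqrt{\Log(m\wedge n)}.
\end{equation}

\begin{lemma}[Comparison with the largest entry]\label{lem:tau}
One has $\tau\less S^*+\min\big(v,\sigma\sqrt{\Log(v/\sigma)}\big)$.
\end{lemma}
\begin{proof}
The tensors $u_a\otimes y_a$ are orthonormal. So the covariance matrix $\Sigma$
of $(\gamma_a)$ is at most $v^2I$, and $\sum_b\Sigma_{ab}^2\le v^2s_a^2$.

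Fix $k$ with $s_k>0$, and let $a\le k$. If
$\norm{\gamma_a-\gamma_b}_2\le s_k/2$, then $\Sigma_{ab}\ge s_a^2/2$. There are
thus at most $4v^2/s_k^2$ such $b$. Hence $\gamma_1,\dots,\gamma_k$ contain an
$s_k/2$-separated subfamily of size at least $ks_k^2/(4v^2)$. Sudakov minoration
gives
\[
 s_k\sqrt{\Log k}\less\E\max_a|\gamma_a|+s_k\sqrt{\Log(v/s_k)}.
\]
The expectation is at most $S^*$, and $s_k\le\sigma\wedge v$.
\end{proof}

The next lemma uses blocks of doubly exponential size, as in \cite{LvHY}.

\begin{lemma}[Peeling]\label{lem:peel}
Suppose that every compression $Y$ of the dilation satisfies
$\Lambda_Y(j)\le B+C_0\sigma_*(Y)\sqrt j$ for all integers $j\ge1$. Then, for
$0<\eps\le1$,
\[
 \E\norm X\le(1+\eps)\big(B+CC_0\tau/\eps\big).
\]
\end{lemma}
\begin{proof}
Put $N_0=1$ and $N_l=2^{2^l}$ for $l\ge1$. Let $E_l\subset\R^{m+n}$ be the
orthogonal complement of the vectors $(u_k,0)$ and $(0,y_k)$ with $k<N_l$. Let
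$Y_l$ be the compression to $E_l$, and $Q_l$ the projection onto
$E_l\ominus E_{l+1}$. Then $\norm{Y_0}=\norm X$, $Y_l=0$ for large $l$, and
\[
 \sigma_*(Y_l)=s_{N_l}\le2\tau2^{-l/2},\qquad\tr Q_l\le2N_{l+1}.
\]
For a large absolute constant $C_1$, define
\[
 \alpha_l=\frac{\eps2^{-l}}{24},\qquad p_l=2^l\lceil C_1\eps^{-2}\rceil,\qquad
 Z_l=\big(\alpha_l^{-1}\tr(Q_lY_l^{2p_l})\big)^{1/2p_l}.
\]

Suppose that $Y_l\ne0$, and let $x$ be a unit eigenvector whose eigenvalue has
modulus $\norm{Y_l}$. If $|Q_lx|^2\ge\alpha_l$, then $\norm{Y_l}\le Z_l$.
Otherwise, testing $Y_{l+1}$ on $x-Q_lx$ gives
$\norm{Y_{l+1}}\ge(1-3\alpha_l)\norm{Y_l}$. Since $\sum_l3\alpha_l=\eps/4$, it
follows that
\[
 (1-\eps/4)\norm X\le\sup_lZ_l.
\]

By hypothesis, $\Lambda_{Y_l}(p_l)\le B':=B+CC_0\tau/\eps$ for all $l$. Therefore
\[
 \E\Big(\frac{Z_l}{e^{\eps/8}B'}\Big)^{2p_l}
 \le\frac{2N_{l+1}}{\alpha_l}\,e^{-\eps p_l/4}\le\frac{\eps2^{-l}}{16}.
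\]
For nonnegative numbers, $\sup_lz_l\le1+\sum_lz_l^{2p_l}$. Hence
$\E\sup_lZ_l\le e^{\eps/4}B'$. Finally, $e^{\eps/4}/(1-\eps/4)\le1+\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:moments}, Lemma~\ref{lem:peel} applies with
$B=C\sigma\sqrt{\Log(v/\sigma)}$ and an absolute $C_0$. Thus
\[
 \E\norm X\less\sigma\sqrt{\Log(v/\sigma)}+\tau.
\]
Lemma~\ref{lem:tau} and \eqref{eq:tau} give the two upper bounds. For the lower
bound, $S^*\le\E\norm X$ and $\sigma\le(\E\norm X^2)^{1/2}\less\E\norm X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Let $J=\lceil J_0\vee\eps^{-100}\rceil$ and $B=\Lambda(4J)+\sqrt2\,v$, where
$\Lambda$ refers to the dilation. For every compression $Y$,
Proposition~\ref{prop:reduce} gives
$\Lambda_Y(j)\le(1+\eps)B+50\sigma_*(Y)\sqrt j$. By Lemma~\ref{lem:lowfree},
\[
 B\le\norm{X_\free}+\eps\sigma+CJv/\eps
 \le(1+\eps)\norm{X_\free}+C\eps^{-101}v.
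\]
Lemma~\ref{lem:peel} yields
$\E\norm X\le(1+\eps)^3\norm{X_\free}+C\eps^{-101}(v+\tau)$. Replace $\eps$ by
$\eps/7$, and use Lemma~\ref{lem:tau} or \eqref{eq:tau}.
\end{proof}

\begin{remark}[Independent entries]\label{rem:indep}
If $X=(a_{ij}g_{ij})$, then $u_k$ and $y_k$ can be chosen among the coordinate
vectors. The $\gamma_k$ are then entries of $X$. The proof gives
$\E\norm X\asymp\sigma+\E\max_{i,j}|a_{ij}g_{ij}|$, which is the spectral norm
estimate of \cite{LvHY}.
\end{remark}

\section{Sharpness of the individual terms}\label{sec:sharp}
The following example is a quadratic fermionic Hamiltonian.

\begin{proposition}[The logarithm is optimal]\label{prop:sharp}
For every integer $q\ge2$ there is a centered symmetric Gaussian matrix of size
$n=2^q$ such that
\[
 S^*\less\sigma_*\sqrt{\Log n}\less\sigma,\qquad
 \Log(v/\sigma)\asymp q,\qquad
 \E\norm X\asymp\sigma\sqrt{\Log(v/\sigma)}.
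\]
\end{proposition}
\begin{proof}
For a symmetric $q\times q$ matrix $H$, let $\widehat H$ be its extension to a
derivation of the exterior algebra of $\R^q$. The eigenvalues of $\widehat H$
are the subset sums of the eigenvalues of $H$. Hence
\[
 \tfrac12\tr|H|\le\norm{\widehat H}\le\tr|H|\le\sqrt q\,\norm H_\HS.
\]
Take $X=\widehat G$, where $G$ is symmetric with independent standard Gaussian
entries on and above the diagonal. Then
$\E\norm X\asymp\E\tr|G|\asymp q^{3/2}$ and $\sigma_*\le\sqrt{2q}$.

There are at most $q^2$ coefficients, each of norm one, so $\sigma\le q$.
Testing on $e_1\wedge\dots\wedge e_{\lfloor q/2\rfloor}$ gives
$\sigma\gtrsim q$. The first assertion follows, since in any bases $X$ has
$n^2$ entries of variance at most $\sigma_*^2$. The bound
$v\le2^{q/2}\sigma_*$ gives $\Log(v/\sigma)\less q$. The reverse inequality
follows from \eqref{eq:weak}.
\end{proof}

\begin{remark}[The remaining terms]
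The supremum over bases in $S^*$ is needed. Let
$X=U\operatorname{diag}(g)U^T$, where $U$ is a normalized Hadamard matrix. Then
$\sigma=v=1$ and $\E\max_{i,j}|X_{ij}|\to0$, while
$\E\norm X\asymp\sqrt{\Log n}$.

The term $v$ in \eqref{eq:free} is needed as well. Let
$X=q^{-1/2}(G\otimes I+I\otimes G')$, with independent $G,G'$ as above. As
$q\to\infty$, one has $\E\norm X\to4$, $\norm{X_\free}\to2\sqrt2$ and
$S^*\to0$.
\end{remark}

\begin{thebibliography}{99}
\raggedright
\bibitem{BBvH}
A. S. Bandeira, M. T. Boedihardjo and R. van Handel,
\emph{Matrix concentration inequalities and free probability},
Invent. Math. 234 (2023), 419--487. arXiv:2108.06312.

\bibitem{BvH}
A. S. Bandeira and R. van Handel,
\emph{Sharp nonasymptotic bounds on the norm of random matrices with
independent entries}, Ann. Probab. 44 (2016), 2479--2506.

\bibitem{BKNPW}
A. S. Bandeira, D. Kunisky, P. Nizi\'c-Nikolac, L. Pesenti and R. Wang,
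\emph{Matrix concentration and equivalent operators on Fock spaces},
arXiv:2610.01982, 2026.

\bibitem{BMM}
W. Bednorz, R. Martynek and R. Meller,
\emph{A candidate proof of the sharp Lata\l a--Strzelecka Gaussian matrix
bound}, arXiv:2609.22927, 2026.

\bibitem{BCY}
F. G. S. L. Brand\~ao, M. Christandl and J. Yard,
\emph{Faithful squashed entanglement},
Comm. Math. Phys. 306 (2011), 805--830. arXiv:1010.1750.

\bibitem{vH}
R. van Handel, \emph{Structured random matrices}, arXiv:1610.05200, 2016.

\bibitem{Ja}
S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem{LvHY}
R. Lata\l a, R. van Handel and P. Youssef,
\emph{The dimension-free structure of nonhomogeneous random matrices},
Invent. Math. 214 (2018), 1031--1080.

\bibitem{LS}
R. Lata\l a and M. Strzelecka,
\emph{Operator $\ell_p\to\ell_q$ norms of Gaussian matrices},
arXiv:2502.02186.

\bibitem{LT}
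M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.

\bibitem{Le}
F. Lehner, \emph{Computing norms of free operators with matrix coefficients},
Amer. J. Math. 121 (1999), 453--486.

\bibitem{LW}
K. Li and A. Winter, \emph{Relative entropy and squashed entanglement},
Comm. Math. Phys. 326 (2014), 63--80. arXiv:1210.3181.

\bibitem{Tr}
J. A. Tropp, \emph{Second-order matrix concentration inequalities},
Appl. Comput. Harmon. Anal. 44 (2018), 700--736. arXiv:1504.05919.
\end{thebibliography}
\end{document}
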